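\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cH{\mathcal H}\def\cN{\mathcal N}\def\cB{\mathcal B}
\def\cO{\mathcal O}\def\cZ{\mathcal Z}\def\cU{\mathcal U}
\def\dd{\mathrm d}

\title{Return to equilibrium for quantum crystals with anharmonic defects of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a pinned quantum harmonic crystal with finitely many anharmonic impurities returns to equilibrium, in every dimension and at every positive temperature. The impurity potentials need be neither small nor convex; arbitrary quartic double wells and cosine potentials are allowed. The impurities may even fill a half-space, in which case every normal state converges to an equilibrium state. In both cases the Liouvillean has absolutely continuous spectrum off its kernel.
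\end{abstract}

\section{Introduction}

This article concerns an infinite lattice of quantum oscillators, some of which are anharmonic. We ask whether the lattice relaxes back to its thermal state after a disturbance. This property is called \emph{return to equilibrium} \cite{R}. For harmonic crystals it reduces to a question about the linear equations of motion; see \cite{GM}. With even one anharmonic particle it has, as far as we know, been established only by perturbation theory.

Maassen \cite{M} treated an oscillator in a harmonic bath by showing that a Dyson series converges uniformly in time. Fidaleo and Liverani \cite{FL} did this for a harmonic chain with an anharmonic impurity, and K\"onenberg \cite{K} for an oscillator coupled to a Bose field. In these works the anharmonic potential is bounded and small. Maassen and Botvich \cite{MB} point out that even their improved estimate does not allow the perturbation to break the convexity of the oscillator potential, so that oscillators with metastable states remain out of reach. A second line of work treats finite-level systems weakly coupled to a field \cite{JP96,BFS,FM,DK}; see the survey \cite{DJP26}, and \cite{MS} for strong coupling with small tunnelling. For classical systems there is a non-perturbative theorem of Jak\v si\'c and Pillet \cite{JP98}. It requires a non-deterministic bath, which excludes the bounded frequency band of a crystal.

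Our aim is to remove the smallness, boundedness and convexity assumptions for crystals. Theorem \ref{finite} gives return to equilibrium for any finite set of impurities with polynomial or bounded analytic potentials. Theorem \ref{half} allows a whole anharmonic half-space, which touches the harmonic part only along its boundary. The bounded band is the main obstacle. A quadratic impurity can trap a vibration outside the band forever (Example \ref{exquad}), and a classical anharmonic one can carry a breather at zero temperature \cite{AS}. A proof therefore has to use both the nonlinearity and the thermal phonons.

Both results follow from Theorem \ref{fields}, which says that the incoming and outgoing phonon fields together generate all observables. The difference of these two fields determines the motion of the boundary at frequencies inside the band. We show that if an observable is determined on a set $J$ of frequencies, then its response to a force on the boundary is determined on the sum of $J$ and the band. The response contains derivatives of the potential, and anharmonicity allows us to repeat the step until all frequencies are covered.

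Several ingredients are classical. Asymptotic fields are constructed by Cook's method, as in \cite{HK}. Causality enters through the boundary uniqueness theorem that underlies the Reeh--Schlieder theorem \cite{SW}. Reaching the interior of a chain by iterated commutators is familiar from the classical theory \cite{EPR}.

Section \ref{main} states the results, Sections \ref{s3} and \ref{s4} contain the proofs, and Section \ref{s5} gives examples. The a priori estimates are proved in the appendix.

\section{Main results}\label{main}

\subsection{Basic definitions and notation}

Fix $d\ge1$, $m>0$ and $\beta\in(0,\infty)$. We write sites as $x=(\ell,z)\in\Z\times\Z^{d-1}$ and call $\ell$ the \emph{layer} of $x$. For $d=1$ the variable $z$ and its dual variable $\theta$ are absent. Put $c_0=m^2+2d$ and
$$(Au)_x=c_0u_x-\sum_{y\sim x}u_y .$$
Throughout the paper the potentials $V_x:\R\to\R$ satisfy the following assumption.

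\medskip\noindent
\textbf{(V)} $V_x=0$ in the layers $\ell<0$. Only finitely many different functions occur among the $V_x$, and each is of one of two types:
\begin{itemize}
\item[(P)] a polynomial of degree at least $4$ which is bounded below;
\item[(B)] a function with a bounded holomorphic extension to a strip around $\R$.
\end{itemize}
The zero function is of type (B), so harmonic sites may occur anywhere.

\medskip
Let $\Lambda_n=\{-n,\dots,n\}^d$ and $p_x=-i\partial/\partial q_x$. On $L^2(\R^{\Lambda_n})$, with $q=0$ outside $\Lambda_n$, put
$$H_n=\tfrac12\sum_xp_x^2+\tfrac12\langle q,Aq\rangle+\sum_xV_x(q_x).$$
Let $\rho_n=e^{-\beta H_n}/\mathrm{Tr}\,e^{-\beta H_n}$, $\omega_n=\mathrm{Tr}(\rho_n\,\cdot)$ and $\tau^n_t(a)=e^{itH_n}ae^{-itH_n}$.

We pass to infinite volume along a free ultrafilter $\cU$ on $\mathbb N$. Write $\|a\|_n^2=\omega_n(a^*a+aa^*)$. Let $\mathcal I$ be the set of norm bounded sequences $(a_n)$ with $\lim_\cU\|a_n\|_n=0$, and let $\mathcal M$ be the set of bounded sequences which multiply $\mathcal I$ into itself from both sides. We use three facts from \cite[Sections 3.1 and 4]{AH}.
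\begin{itemize}
\item[(U1)] $\mathbf M=\mathcal M/\mathcal I$ is a von Neumann algebra, and $\omega=\lim_\cU\omega_n$ is a faithful normal state on it.
\item[(U2)] The groups $\tau^n$, acting termwise, define a group $\tau$ on $\mathbf M$, and $t\mapsto\tau_{-\beta t}$ is the modular group of $\omega$. Thus $\omega$ is a $\beta$-KMS state.
\item[(U3)] A bounded sequence belongs to $\mathcal M$ if it can be approximated in $\lim_\cU\|\cdot\|_n$ by bounded sequences with $\tau^n$-spectra in a fixed compact set. By convolution with the Fej\'er kernel, this holds if $\sup_n\|\tau_t^n(a_n)-a_n\|_n\to0$ as $t\to0$.
\end{itemize}

A \emph{local observable} is a bounded operator on $L^2(\R^\Lambda)$ with $\Lambda$ finite. As an eventually constant sequence it defines an element of $\mathbf M$ (Proposition \ref{apriori}). Let $M\subset\mathbf M$ be the von Neumann algebra generated by all $\tau_t(a)$ with $a$ local. For local $a_1,\dots,a_j$ we have
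\begin{equation}\label{corr}
\omega\big(\tau_{t_1}(a_1)\cdots\tau_{t_j}(a_j)\big)=\lim_\cU\omega_n\big(\tau^n_{t_1}(a_1)\cdots\tau^n_{t_j}(a_j)\big).
\end{equation}
We let $M$ act on the GNS space $\cH$ of $\omega$, with cyclic and separating vector $\Omega$. Inner products are antilinear in the first argument. The \emph{Liouvillean} $L$ is defined by $e^{itL}a\Omega=\tau_t(a)\Omega$, and the modular operator is $e^{-\beta L}$. We denote by $\cZ$ the centre of $M$, and by $E_\cZ$ the $\omega$-preserving conditional expectation onto $\cZ$.

For a pair $f=(u,v)$ of real finitely supported sequences put
$$\phi(f)=\sum_x(u_xp_x-v_xq_x),\qquad W(f)=e^{i\phi(f)}.$$
In Section \ref{s3} the Weyl operators $W(f)$ are extended by continuity to $f\in\ell^1\times\ell^1$.

The symbol of $A$ at $(\alpha,\theta)\in\T\times\T^{d-1}$ is $\varpi^2$, where
$$\varpi(\alpha,\theta)=\Big(m^2+2-2\cos\alpha+\sum_i(2-2\cos\theta_i)\Big)^{1/2}.$$
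With $m_+=\sqrt{m^2+4d}$, define the open symmetric sets
$$\cB=\{(\pm\varpi(\alpha,\theta),\theta):0<\alpha<\pi,\ \theta\in\T^{d-1}\},\qquad I=\{\lambda:m<|\lambda|<m_+\}.$$
The band $I$ is the projection of $\cB$ to $\R$.

Consider a real solution of $\ddot u+Au=0$ on $\Z^d$ which is odd in $\ell$, and whose initial data have smooth Fourier transforms vanishing near $\{\sin\alpha=0\}$. Its restriction to $\ell<0$, extended by zero, is called a \emph{packet}. The \emph{trace} of a packet is $k(t,z)=u_{(-1,z)}(t)$. Each half of $\cB$ is diffeomorphic to $(0,\pi)\times\T^{d-1}$, and with $\alpha=\alpha(\lambda,\theta)$ we have
\begin{equation}\label{packet}
u_{(-j,z)}(t)=\int_\cB\hat k(\lambda,\theta)\,e^{i(\lambda t+\theta\cdot z)}\,\frac{\sin j\alpha}{\sin\alpha}\,\dd\lambda\,\dd\theta,\qquad j\ge0 .
\end{equation}
Hence the traces are exactly the real functions with $\hat k\in C_c^\infty(\cB)$. A packet and its time derivatives decrease rapidly in $x$, locally uniformly in $t$. For fixed $x$ they decrease rapidly in $t$.

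\subsection{Main theorems}

We begin with finitely many impurities. Since every finite set lies in a half-space, the first condition in (V) only fixes the coordinates in this case.

\begin{theorem}\label{finite}
Suppose that $V_x=0$ for all but finitely many $x$. Then the limits \eqref{corr} exist along the full sequence, and $M$ is the Araki--Woods factor of the harmonic crystal. The kernel of $L$ is $\mathbb C\Omega$, and $L$ is absolutely continuous on $\Omega^\perp$. For every normal state $\psi$ on $M$,
$$\lim_{t\to\pm\infty}\psi(\tau_t(a))=\omega(a),\qquad a\in M.$$
\end{theorem}

With infinitely many impurities, $\omega$ need not be a pure phase, and the dynamics preserves the weights of the phases. Our second result shows that nothing else is preserved.

\begin{theorem}\label{half}
Under assumption {\rm(V)}, the kernel of $L$ is $\overline{\cZ\Omega}$, and $L$ is absolutely continuous on its orthogonal complement. For every normal state $\psi$ on $M$,
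$$\lim_{t\to\pm\infty}\psi(\tau_t(a))=\psi(E_\cZ(a)),\qquad a\in M,$$
and the limit is a $\beta$-KMS state.
\end{theorem}

Since $\Omega$ is separating, this has the following immediate consequence.

\begin{corollary}\label{noosc}
If $0\ne a\in M$ and $\tau_t(a)=e^{i\lambda t}a$ for all $t$, then $\lambda=0$ and $a\in\cZ$. If $M$ is a factor, then every normal state converges to $\omega$.
\end{corollary}

Both theorems rest on our third result.

\begin{theorem}\label{fields}
For every packet $u$ the strong limits
$$W_\pm(u)=\lim_{t\to\pm\infty}\tau_t\big(W(u(t),\dot u(t))\big)$$
exist. The von Neumann algebra $N$ generated by all $W_+(u)$ and $W_-(u)$ equals $M$.
\end{theorem}

\begin{remark}
Where the perturbative methods apply, they can give more than we do, such as a rate of convergence \cite{K}. We obtain no rate. We also do not claim that the incoming fields alone generate $M$, or that $M$ is a factor when there are infinitely many impurities.
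\end{remark}

\begin{remark}
The proof does not cover the classical crystal. It uses the fact that commutators at different times are bounded uniformly in time, whereas Poisson brackets may grow exponentially.
\end{remark}

\section{Proof of Theorem \ref{fields}}\label{s3}

We first collect several auxiliary statements. Let $\cO$ be the algebra of operators which, for some finite $\Lambda$, map the Schwartz space on $\R^\Lambda$ continuously into itself, together with their formal adjoints. For $P\in\cO$ put $\delta P=i[H_n,P]$ with $n$ large. This is a derivation of $\cO$, and
$$\delta q_x=p_x,\qquad\delta p_x=-(Aq)_x-V_x'(q_x).$$
Let $K_\Lambda=1+\sum_{x\in\Lambda}(p_x^2+q_x^2)$. Every $P\in\cO$ is bounded relative to a power of some $K_\Lambda$.

\begin{proposition}\label{apriori}
{\rm(i)} Every local observable $a$ satisfies $\sup_n\|\tau^n_t(a)-a\|_n\to0$ as $t\to0$. The resulting embedding of the bounded operators on $L^2(\R^\Lambda)$ into $\mathbf M$ is normal.

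{\rm(ii)} Uniformly in $n$, $x\in\Lambda_n$ and $\Lambda\subset\Lambda_n$,
$$\omega_n(|q_x|^r)^{1/r}\le C\sqrt r\quad(r\ge2),\qquad\omega_n(K_\Lambda^j)\le C(j,|\Lambda|).$$
The same bounds hold for $\omega$. In particular $P\Omega$ is defined for every $P\in\cO$.

{\rm(iii)} For $P\in\cO$, the vector $P[t]:=e^{itL}P\Omega$ is differentiable in $t$, with derivative $(\delta P)[t]$.
\end{proposition}

This is proved in the appendix. The commutant $M'$ preserves the common domain of all powers of all $K_\Lambda$, and commutes with $\cO$ on that domain.

By (ii), $\|(W(f)-1)\Omega\|\le\|\phi(f)\Omega\|\le C\|f\|_1$. The Weyl relations then give
\begin{equation}\label{lip}
\|(W(f)-W(f'))\Omega\|\le C(1+\|f\|_1)\|f-f'\|_1 .
\end{equation}
Since $\Omega$ is separating, $W$ extends to a strongly continuous family of unitaries of $M$ indexed by $\ell^1\times\ell^1$. The vectors $\phi(f)\Omega$ extend as well, and $\frac{\dd}{\dd\epsilon}W(\epsilon f)\Omega=i\phi(f)\Omega$ at $\epsilon=0$.

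Let $u(t)$ be a real $C^2$ path with fixed finite support, and put $f(t)=(u(t),\dot u(t))$ and $h=\ddot u+Au$. Conjugation by $W(f)$ gives $W^*qW=q-u$ and $W^*pW=p-\dot u$. Moreover,
$$\tfrac{\dd}{\dd t}W(f)=iW(f)\big(\phi(\dot f)+\tfrac12\langle u,\ddot u\rangle-\tfrac12\|\dot u\|_2^2\big).$$
Adding $\delta W(f)=iW(W^*H_nW-H_n)$, we obtain
\begin{equation}\label{duh}
\frac{\dd}{\dd t}\,e^{itL}W(f)\Omega=ie^{itL}W(f)\Big(\tfrac12\langle u,h\rangle-\sum_xh_xq_x+\sum_x\big(V_x(q_x-u_x)-V_x(q_x)\big)\Big)\Omega .
\end{equation}

\begin{lemma}\label{cook}
Let $u$ be a packet with trace $k$, and let $f=(u,\dot u)$. The limits $W_\pm(u)$ exist and are unitary. If $D=W_\pm(u)-\tau_t(W(f(t)))$, then $\|D\Omega\|+\|D^*\Omega\|$ decreases rapidly as $t\to\pm\infty$. The algebra $N$ is $\tau$-invariant. Finally, there are vectors $\xi_\pm$ in $\cN:=\overline{N\Omega}$ such that
\begin{equation}\label{yf}
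e^{itL}\phi(f(t))\Omega=\xi_-+\int_{-\infty}^t\sum_zk(s,z)\,q_{(0,z)}[s]\,\dd s,
\end{equation}
and both sides tend to $\xi_+$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Apply \eqref{duh} to truncations of $u$, integrate, and remove the truncation. The potential terms vanish because $u$ is supported in $\ell<0$. The sequence $h$ equals $-k$ on layer $0$ and vanishes elsewhere. With $Y(s)=\sum_zk(s,z)q_{(0,z)}\Omega$ we therefore have
$$e^{itL}W(f(t))\Omega=W(f(0))\Omega+i\int_0^te^{isL}W(f(s))Y(s)\,\dd s .$$
The norm of $Y(s)$ decreases rapidly. This gives convergence on $\Omega$ at the stated rate, and hence strong convergence. Replacing $u$ by $-u$ gives the same for the adjoints. Also $\tau_s(W_\pm(u))=W_\pm(u(\cdot-s))$, so $N$ is invariant.

Now replace $u$ by $\epsilon u$ and differentiate at $\epsilon=0$, both for finite $t$ and for $t=\pm\infty$. By dominated convergence this gives \eqref{yf}, with $i\xi_\pm$ equal to the derivative of $W_\pm(\epsilon u)\Omega\in\cN$.
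\end{proof}

Let $\Pi$ be the orthogonal projection onto $\cN$. Since $N$ is invariant under the modular group, Takesaki's theorem \cite{T} provides a conditional expectation $E:M\to N$ with $\Pi a\Pi=E(a)\Pi$. The projection $\Pi$ commutes with $L$ and with the modular conjugation $\mathcal J$. If $a\in M$ and $a\Omega\in\cN$, then $a=E(a)\in N$.

Let $\mathcal T$ be the set of self-adjoint $b\in M'$ with $\Pi b\Pi=0$. For $b\in\mathcal T$ define
$$B_b(\xi,\eta)=-2\,\mathrm{Im}\langle b\xi,\eta\rangle .$$
This is a bounded real bilinear form on $\cH$ which vanishes on $\cN\times\cN$.

\begin{lemma}\label{form}
Let $P,Q\in\cO$ be symmetric.
\begin{itemize}
\item[\rm(a)] A vector $\xi$ lies in $\cN$ if and only if $\langle b\Omega,\xi\rangle=0$ for all $b\in\mathcal T$.
\item[\rm(b)] $B_b(Q[t],P[t])=\langle b\Omega,(i[Q,P])[t]\rangle$.
\item[\rm(c)] If $P\Omega\in\cN$, then $P^r\Omega\in\cN$ for all $r\in\mathbb N$.
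\end{itemize}
\end{lemma}

\begin{proof}
Every $b\Omega$ with $b\in\mathcal T$ is orthogonal to $\cN$. For self-adjoint $a\in M$, the operator $b=\mathcal J(a-E(a))\mathcal J$ lies in $\mathcal T$, and $b\Omega=(1-\Pi)\mathcal Ja\Omega$. These vectors are total in $\cN^\perp$, which proves (a).

For $t=0$, the right side of (b) equals $i\langle bQ\Omega,P\Omega\rangle-i\langle bP\Omega,Q\Omega\rangle$, which is the left side. For other $t$, replace $b$ by $e^{-itL}be^{itL}$.

Part (c) follows by induction from (a) and $\langle b\Omega,P^{r+1}\Omega\rangle=\langle bP\Omega,P^r\Omega\rangle$.
\end{proof}

We need some terminology. Let $G$ be an open subset of the dual of a group $\R^i\times\Z^j$. A \emph{test function for} $G$ is the inverse Fourier transform of an element of $C_c^\infty(G)$. A bounded function \emph{avoids} $G$ if its integral against every test function for $G$ vanishes. This property is local in $G$, and for a product set it suffices to check it on products of test functions. The \emph{spectrum} of a function is the complement of the largest open set which it avoids.

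A \emph{row} is a family $(P_z)_{z\in\Z^{d-1}}$ of symmetric elements of $\cO$ such that the translates of $P_z$ by $-(0,z)$ form a finite set. For a row we have $\sup_z\|P_z\Omega\|<\infty$, and by (V) the family $(\delta P_z)$ is again a row. A symmetric open set $G\subset\R\times\T^{d-1}$ is a \emph{gap} of the row if $(t,z)\mapsto(1-\Pi)P_z[t]$ avoids $G$.

The next proposition is the central step.

\begin{proposition}\label{gap}
Let $(P_z)$ be a row with gap $G$ which acts only on layers $\ell\ge0$. Then for every $j\ge0$ the row $\big(i[\delta^jq_{(0,z)},P_z]\big)$ has the gap $G+\cB$.
\end{proposition}

\begin{proof}
Fix $b\in\mathcal T$, a real test function $\chi$ for $G$, and a packet with trace $k$. The vectors $\xi_-$ and $\sum_z\int\chi(t,z)P_z[t]\,\dd t$ both lie in $\cN$. Hence
$$\sum_z\int\chi(t,z)B_b(\xi_-,P_z[t])\,\dd t=0 .$$
For each $t$, express $\xi_-$ by \eqref{yf} at that same time $t$. The variables occurring in $\phi(f(t))$ commute with $P_z$, so this term contributes nothing by Lemma \ref{form}(b). What remains is
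$$\sum_{z,z'}\iint\chi(t,z)\,k(s,z')\,1_{s\le t}\,B_b\big(q_{(0,z')}[s],P_z[t]\big)\,\dd s\,\dd t=0 .$$
By linearity this holds for all complex test functions $\chi$ for $G$ and $k$ for $\cB$. Substitute $s=t-r$ and $z'=z-y$. We find that the bounded function
$$C(t,z;r,y)=1_{r\ge0}\,B_b\big(q_{(0,z-y)}[t-r],P_z[t]\big)$$
avoids the open set $\{(\zeta_1+\zeta_2,-\zeta_2):\zeta_1\in G,\ \zeta_2\in\cB\}$.

Fix $\zeta\in G+\cB$. The last set contains a nonempty open product $U\times(I_0\times\Theta)$, where $\zeta\in U$, $I_0$ is an interval and $\Theta\subset\T^{d-1}$. Take test functions $\chi_1$ for $U$ and $g$ for $\Theta$, and put
$$F(r)=\sum_yg(y)\sum_z\int\chi_1(t,z)\,C(t,z;r,y)\,\dd t .$$
The function $F$ is bounded, vanishes for $r<0$, and avoids $I_0$. Its Fourier--Laplace transform is thus holomorphic in a half-plane, with distributional boundary value zero on an interval. Such a function vanishes identically \cite[Section 2-5]{SW}. Therefore $F=0$.

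By Proposition \ref{apriori}, $C$ is smooth in $r\ge0$, and each derivative is uniformly bounded. Differentiating $F$ $j$ times at $r=0+$ and using Lemma \ref{form}(b), we get $\sum_yg(y)c(y)=0$, where
$$c(y)=\sum_z\int\chi_1(t,z)\,\big\langle b\Omega,(i[\delta^jq_{(0,z-y)},P_z])[t]\big\rangle\,\dd t .$$
The commutator vanishes for large $|y|$, uniformly in $z$. So $\sum_yc(y)e^{i\theta\cdot y}$ is a trigonometric polynomial which vanishes on $\Theta$, and hence $c(0)=0$. Since $b$, $\zeta$ and $\chi_1$ were arbitrary, Lemma \ref{form}(a) completes the proof.
\end{proof}

We shall use two of these commutators.

\begin{lemma}\label{comm}
Let $x=(\ell,z)$ with $\ell\ge0$, and let $F$ be smooth with polynomially bounded derivatives. Then
$$i[\delta^{2\ell+1}q_{(0,z)},F(q_x)]=F'(q_x),\qquad
i[\delta^{2\ell+3}q_{(0,z)},q_x]=-\sum_{j=0}^\ell\big(c_0+V''_{(j,z)}(q_{(j,z)})\big).$$
\end{lemma}

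\begin{proof}
Give weight $2j$ to functions of a position variable in layer $j$, and weight $2j+1$ to the momenta in that layer. Let $\cO_r$ be the algebra generated by those of weight at most $r$. Then $\delta\cO_r\subset\cO_{r+1}$ and $\delta p_{(j,z)}\in q_{(j+1,z)}+\cO_{2j}$. By induction,
$$D_\ell:=\delta^{2\ell+1}q_{(0,z)}\in p_x+\cO_{2\ell-1}.$$
Elements of $\cO_{2\ell-1}$ act only on layers below $\ell$. This proves the first identity.

In particular $i[D_\ell,q_x]=1$ and $[D_\ell,p_x]=0$. Applying $\delta$ gives $[\delta D_\ell,q_x]=0$, and then
$$[\delta^2D_\ell,q_x]=-[\delta D_\ell,p_x]=[D_\ell,\delta p_x].$$
Thus $a_\ell=i[D_{\ell+1},q_{(\ell,z)}]$ satisfies $a_\ell=-c_0-V_x''(q_x)+a_{\ell-1}$, with $a_{-1}=0$.
\end{proof}

The last lemma provides a gap to start from. Put $Q_x(t)=(1-\Pi)q_x[t]$. This function and each of its time derivatives is bounded in $(t,x)$, and
\begin{equation}\label{modN}
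\ddot Q_x+(AQ)_x=-(1-\Pi)V_x'(q_x)[t].
\end{equation}

\begin{lemma}\label{seed}
Let $\ell\ge0$, and suppose that $V_x'(q_x)\Omega\in\cN$ for all $x$ in layers below $\ell$. Then $(q_{(j,z)})_z$ has the gap $\cB$ for every $j\le\ell$.
\end{lemma}

\begin{proof}
For $j=0$ this is \eqref{yf} with $t=+\infty$. On a layer where its right side vanishes, \eqref{modN} transfers the gap from that layer and one of its neighbours to the other neighbour. It is therefore enough to treat $j=-1$.

Fix $\eta\in\cH$ and a real test function $\chi$ for $\cB$. For $x$ in layers $j\le0$ put
$$R_x(t)=\sum_{z'}\int\chi(s,z')\,\langle\eta,Q_{x+(0,z')}(t+s)\rangle\,\dd s .$$
Then $R$ vanishes on layer $0$. Its odd extension, again denoted by $R$, is a bounded solution of $\ddot R+AR=0$ on $\Z^d$. The spectrum of $R$ lies in the compact set
$$\{(\lambda,\alpha,\theta):|\lambda|=\varpi(\alpha,\theta),\ (\lambda,\theta)\in\operatorname{supp}\hat\chi\},$$
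on which $\sin\alpha\ne0$. Hence the spectrum of the sequence $R(0)$ is disjoint from $\{\sin\alpha=0\}$.

Next take a packet with $u(0)=0$. Write \eqref{yf} at $t=0$ for its translate by $(0,z')$. Apply $(1-\Pi)e^{isL}$, pair with $\eta$, and integrate against $\chi(s,z')$. The right side vanishes because $R=0$ on layer $0$. Therefore $\sum_x\dot u_x(0)R_x(0)=0$. Since $R(0)$ is odd and the packet is arbitrary, the spectrum of $R(0)$ is contained in $\{\sin\alpha=0\}$.

It follows that $R(0)=0$. At $x=(-1,0)$ this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
The limits exist by Lemma \ref{cook}. We prove $N=M$ in three steps.

\emph{Step 1: $V_x'(q_x)\Omega$ and $V_x''(q_x)\Omega$ lie in $\cN$ for every $x$.}
This is trivial in the negative layers. Let $\ell\ge0$ and assume it for all layers below $\ell$. By Lemma \ref{seed}, the row $(q_{(\ell,z)})$ has the gap $\cB$. By Proposition \ref{gap} and the second identity of Lemma \ref{comm}, the row $(V''_{(\ell,z)}(q_{(\ell,z)}))$ has the gap $\cB+\cB$. Here the terms from the lower layers drop out by the induction hypothesis.

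Given $\theta$, choose $\theta'$ with $2\theta'=\theta$, and $\lambda$ with $(\pm\lambda,\theta')\in\cB$. This shows that $(0,\theta)\in\cB+\cB$. By compactness, $\cB+\cB$ contains $J_0\times\T^{d-1}$ for some open interval $J_0$ centred at zero.

Fix $x=(\ell,z)$. For a symmetric open set $J\subset\R$, say that a symmetric $P\in\cO$ has the gap $J$ if $\chi(L)P\Omega\in\cN$ for all $\chi\in C_c^\infty(J)$. Equivalently, the row with entry $P$ at $z$ and zero elsewhere has the gap $J\times\T^{d-1}$. We have just shown that $V_x''(q_x)$ has the gap $J_0$. Since $(J\times\T^{d-1})+\cB=(J+I)\times\T^{d-1}$, Proposition \ref{gap} and Lemma \ref{comm} give two rules:
\begin{itemize}
\item[(R1)] if $F(q_x)$ has the gap $J$, then $F'(q_x)$ has the gap $J+I$;
\item[(R2)] if $q_x$ has the gap $J$, then $V''_x(q_x)$ has the gap $J+I$.
\end{itemize}
Put $J_{r+1}=J_r+I$. The sum of $r$ copies of $I$ is a union of intervals of length $r(m_+-m)$, with consecutive ones shifted by $m_++m$. For large $r$ it equals $(-rm_+,rm_+)$. So every compact set is contained in $J_r$ for all large $r$.

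Suppose that $V_x$ is of type (P), with degree $D$. By (R1), the nonconstant affine function $V_x^{(D-1)}(q_x)$ has the gap $J_{D-3}$. Since $\Omega\in\cN$, so does $q_x$. By (R2), $V_x''(q_x)$ has the gap $J_{D-2}$. Repeating this cycle, we see that $q_x$ has the gap $J_{D-3+r(D-2)}$ for every $r$. Hence $q_x\Omega\in\cN$, and Lemma \ref{form}(c) gives the claim.

Suppose that $V_x$ is of type (B). By (R1), $V_x^{(r+2)}(q_x)$ has the gap $J_r$. Fix $\chi\in C_c^\infty(\R)$ and consider
$$\Phi(a)=(1-\Pi)\chi(L)V_x'(q_x+a)\Omega .$$
This function is holomorphic in a strip around $\R$, and all but finitely many of its derivatives vanish at $0$. It is thus a polynomial. It is bounded on $\R$, so it is constant. Its average over $[0,T]$ is $O(1/T)$, because $V_x$ is bounded. Hence $\Phi=0$. Since $\chi$ is arbitrary, the identities $\Phi(0)=\Phi'(0)=0$ give the claim.

\emph{Step 2: $q_x\Omega\in\cN$ for every $x$.}
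By Step 1, $\ddot Q+AQ=0$ on $\Z^d$. By Lemma \ref{seed}, every layer of $Q$ avoids $\cB$. The spectrum of $Q$ is therefore contained in $\{\sin\alpha=0\}$. A bounded sequence on $\Z$ with spectrum in $\{0,\pi\}$ has period two, so
\begin{equation}\label{per}
Q_{(\ell+2,z)}=Q_{(\ell,z)} .
\end{equation}

Let $v$ be real and finitely supported in the negative layers. Write $q(v)=\sum v_xq_x$ and $p(v)=\sum v_xp_x$, and let $\nu$ be the spectral measure of $L$ in the vector $q(v)\Omega$. Taking the expectations of
$$i[p(v),q(v)]=\|v\|_2^2,\qquad i[\delta p(v),p(v)]=\langle v,Av\rangle$$
gives $2\int\lambda\,\dd\nu=\|v\|_2^2$ and $2\int\lambda^3\,\dd\nu=\langle v,Av\rangle$. The KMS condition gives $\nu(-\dd\lambda)=e^{-\beta\lambda}\nu(\dd\lambda)$. For $\lambda>0$ we have $\lambda^2(1+e^{-\beta\lambda})\le C(\lambda+\lambda^3)(1-e^{-\beta\lambda})$. Consequently
$$\|p(v)\Omega\|^2=\int\lambda^2\,\dd\nu\le C\|v\|_2^2 .$$

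Given $x=(\ell,z)$, let $v$ equal $1/r$ on $r$ sites of the form $(\ell-2j,z)$ in the negative layers, and zero elsewhere. By \eqref{per}, $\dot Q_x(0)=(1-\Pi)p(v)\Omega$. This has norm $O(r^{-1/2})$, so $\dot Q_x(0)=0$. Applying $e^{itL}$ gives $\dot Q=0$, and hence $AQ=0$. Since $Q$ is bounded and $c_0>2d$, we conclude that $Q=0$.

\emph{Step 3: $N$ contains the local Weyl operators.}
By Step 2 and Lemma \ref{form}(c), all the vectors $q_x^r\Omega$ lie in $\cN$. The exponential series converges on $\Omega$ by Proposition \ref{apriori}(ii). Hence $e^{icq_x}\Omega\in\cN$, and so $e^{icq_x}\in N$, for all real $c$.

Fix $a\in\R$ and $T>0$. Apply \eqref{duh} on $[0,T]$ to the path which equals $at/T$ at $x$ and vanishes elsewhere. The right side of \eqref{duh} is bounded by a constant independent of $T$. We have $W(f(0))=e^{-iaq_x/T}\in N$, while $W(f(T))$ is a phase times $e^{-iaq_x/T}e^{iap_x}$. The space $\cN$ is invariant under $N$ and under $e^{itL}$. Therefore
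$$\operatorname{dist}(e^{iap_x}\Omega,\cN)\le CT .$$
Letting $T\to0$ gives $e^{iap_x}\in N$.

Thus $N$ contains all local observables. It is $\tau$-invariant, so $N=M$.
\end{proof}

\section{Proofs of Theorem \ref{half} and Theorem \ref{finite}}\label{s4}

We use the theorem of F.~and M.~Riesz in the following form: a finite complex measure on $\R$ whose Fourier transform is square integrable on a half-line is absolutely continuous. To reduce this to the usual form, subtract an $L^2$ density with the same transform on that half-line. Then multiply by a strictly positive Schwartz function with compactly supported transform. The result is a finite measure whose transform vanishes on a half-line.

\begin{proof}[Proof of Theorem \ref{half}]
A \emph{smoothing} of $a\in M$ is an operator $\int e^{-j(s-\zeta)^2}\tau_s(a)\,\dd s$, with $j\in\mathbb N$ and $\zeta\in\mathbb C$. Let $\mathfrak a$ be the algebra generated by the smoothings of local Weyl operators, and $\mathfrak w$ the algebra generated by the smoothings of the $W_\pm(u)$. Both are $*$-algebras of entire elements, invariant under complex time translations. Both are $\sigma$-weakly dense in $M$; for $\mathfrak w$ this is Theorem \ref{fields}. For every entire $a$ there is a unique $a'\in M'$ with $a'\Omega=a\Omega$. It satisfies
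\begin{equation}\label{prime}
(a_1a_2)'=a_2'a_1',\qquad (a')^*=\big(\tau_{i\beta}(a^*)\big)' .
\end{equation}

On $M$ consider the $\tau$-invariant norm
$$\|D\|_*=\sup\{|\langle b\Omega,D\Omega\rangle|:b\in M',\ \|b\|\le1\}.$$
For any $a\in M$ we have $\|aD\|_*\le\|a\|\|D\Omega\|$ and $\|Da\|_*\le\|a\|\|D^*\Omega\|$. If $a$ is entire, then also
\begin{equation}\label{module}
\|aD\|_*\le\|(a^*)'\|\,\|D\|_*,\qquad\|Da\|_*\le\|a'\|\,\|D\|_* .
\end{equation}

Let $a$ be a local Weyl operator. By the Weyl relations and \eqref{packet}, $\|[W(u(t),\dot u(t)),a]\|$ decreases rapidly in $t$. Together with Lemma \ref{cook}, this shows that
$$\|[W_\pm(u),\tau_t(a)]\|_*\quad\text{decreases rapidly as }t\to\pm\infty .$$
This property survives smoothing in either argument. By \eqref{module} and the Leibniz rule, it extends to all $a\in\mathfrak a$.

Now let $w$ be a smoothing of some $W_\pm(u)$, and let $a\in\mathfrak a$ and $b\in M'$. Then
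$$\langle b\Omega,[w,\tau_t(a)]\Omega\rangle=\langle(w-w')^*b\Omega,e^{itL}a\Omega\rangle$$
is the Fourier transform of a finite measure, and it decreases rapidly on a half-line. The measure is therefore absolutely continuous. Let $P_s$ be the projection onto the singular subspace of $L$, which includes the eigenvectors. The singular part of the measure has total mass $\langle b\Omega,(w-w')P_sa\Omega\rangle$, so this number is zero. By density, $(w-w')P_s=0$. By \eqref{prime}, this extends to all $w\in\mathfrak w$.

Let $\xi=P_s\xi$ and $w_1,w_2\in\mathfrak w$. Using \eqref{prime} again, we get
$$\langle\xi,w_1w_2\xi\rangle=\langle(w_2')^*\xi,w_1\xi\rangle=\langle\xi,\tau_{-i\beta}(w_2)w_1\xi\rangle .$$
So $\langle\xi,\cdot\,\xi\rangle$ is a positive normal KMS functional. These functionals are exactly those given by a density with respect to $\omega$ which is affiliated with $\cZ$ \cite[Proposition 5.3.29]{BR}. In particular they are invariant under $E_\cZ$. Since $P_s\Omega=\Omega$, polarization yields
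$$\langle a\Omega,\xi\rangle=\langle E_\cZ(a)\Omega,\xi\rangle,\qquad a\in M .$$
Hence $\xi\in\overline{\cZ\Omega}$. Conversely, the modular group fixes $\cZ$ pointwise, so $\overline{\cZ\Omega}\subset\ker L$. This proves the spectral statement.

For $b_1,b_2\in M'$ and $a\in M$, the Riemann--Lebesgue lemma now gives
$$\langle b_1\Omega,\tau_t(a)b_2\Omega\rangle=\langle b_2^*b_1\Omega,e^{itL}a\Omega\rangle\longrightarrow\langle b_1\Omega,E_\cZ(a)b_2\Omega\rangle .$$
Since $M'\Omega$ is dense and $\tau_t(a)$ is bounded, $\tau_t(a)\to E_\cZ(a)$ $\sigma$-weakly. The state $\psi\circ E_\cZ$ has a central density, so it is a KMS state.
\end{proof}

For Theorem \ref{finite} it remains to identify $M$. This is a case of the perturbation theory of KMS states \cite{KL,DJP03}. We give a direct argument adapted to our construction.

\begin{proof}[Proof of Theorem \ref{finite}]
Put $V=\sum_xV_x(q_x)$, and let the superscript $0$ refer to the crystal with all $V_x=0$. The relative entropies satisfy
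$$S(\omega_n\|\omega_n^0)+S(\omega_n^0\|\omega_n)=\beta\big(\omega^0_n(V)-\omega_n(V)\big)\le C .$$
For $0\le a\le1$, monotonicity of relative entropy gives $\omega_n(a)\log(1/\omega_n^0(a))\le C+\log2$, and likewise with the states exchanged. The two sequences of states therefore define the same set $\mathcal I$, and hence the same algebra $\mathbf M$. So $\omega^0$ and $\tau^0$ are defined on $\mathbf M$ and satisfy (U1) and (U2).

Let $M_0\subset\mathbf M$ be generated by the local observables at time zero. On Weyl operators, $\omega^0$ is the quasi-free thermal state of the infinite harmonic crystal. As $\omega^0$ is faithful and normal, $M_0$ is isomorphic to the corresponding Araki--Woods algebra, which is a factor \cite{AW}. The finite volume linear flows converge in $\ell^1$, and \eqref{lip} holds for $\|\cdot\|_n$ uniformly in $n$. Hence $\tau^0$ leaves $M_0$ invariant and acts on it as the free dynamics.

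Put $V^R=\min(V,R)$ and
$$\Gamma_n(t)=e^{itH_n}e^{-itH_n^0},\qquad\Gamma^R_n(t)=e^{it(H^0_n+V^R)}e^{-itH_n^0}.$$
These sequences define unitaries $\Gamma(t),\Gamma^R(t)\in\mathbf M$. To see this, apply (U2), which holds for any sequence of faithful normal states, to $2\times2$ matrices with the states $\frac12(\omega_n\oplus\omega_n^0)$. Up to a phase, the evolution of the off-diagonal matrix unit has the entry $\Gamma_n(t)$. The same argument applies with $V^R$ in place of $V$.

We have
$$\Big\|\Gamma^R_n(t)-1-i\int_0^t\tau_s^{0,n}(V^R)\,\dd s\Big\|\le C_Rt^2 .$$
By Proposition \ref{apriori}(i), $(\Gamma^R(t)-1)/t\to iV^R$ strongly as $t\to0$. The cocycle identity then gives $\frac{\dd}{\dd t}\Gamma^R(t)=i\Gamma^R(t)\tau^0_t(V^R)$. So $\Gamma^R(t)$ is given by its Dyson series and lies in $M_0$. By Duhamel's formula, in the Hilbert--Schmidt norm,
$$\big\|\big(\Gamma_n^R(t)\Gamma_n(t)^*-1\big)\rho_n^{1/2}\big\|_{\rm HS}\le|t|\,\omega_n\big((V-V^R)^2\big)^{1/2}.$$
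By Proposition \ref{apriori}(ii), the right side tends to zero as $R\to\infty$, uniformly in $n$. Thus $\Gamma^R(t)\to\Gamma(t)$ strongly, and $\Gamma(t)\in M_0$.

It follows that $\tau_t=\Gamma(t)\tau_t^0(\cdot)\Gamma(t)^*$ leaves $M_0$ invariant, so $M=M_0$. This description of $\tau$ does not depend on $\cU$. Neither does $\omega$, since it is the unique normal KMS state on the factor $M$. Hence \eqref{corr} converges along the full sequence. The other assertions follow from Theorem \ref{half} with $\cZ=\mathbb C$.
\end{proof}

\section{Examples}\label{s5}

The following examples show the scope of the results and the role of assumption (V).

\begin{example}
Place at the origin the potential $V(q)=gq^4-\mu q^2$, with $g>0$ and $\mu>c_0/2$. The particle at the origin then moves in a double well and is linearly coupled to a harmonic bath. This is the metastable situation that the Dyson series does not reach \cite{MB}. Theorem \ref{finite} applies for every barrier height and every temperature. It also applies to $V(q)=g\cos q$ for all real $g$, and to any real potential which is the Fourier transform of a measure with an exponential moment.
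\end{example}

\begin{example}\label{exquad}
Degree two cannot be allowed in (P). Let $d=1$, and place $V(q)=\mu q^2/2$ with $\mu>0$ at the origin. Choose $s\in(0,1)$ with $s^{-1}-s=\mu$. The sequence $v_x=(-s)^{|x|}$ is an eigenvector of the perturbed matrix $A$, with eigenvalue $m^2+2+\sqrt{4+\mu^2}$. Hence $q(v)$ oscillates forever, and return to equilibrium fails. By Theorem \ref{finite}, adding $gq^4$ with any $g>0$ restores it, however far the localized frequency lies above the band.
\end{example}

\begin{example}
Let $d=1$ and $V_x(q)=gq^4+\mu_xq^2$ for $x\ge0$. Here $g>0$, and $(\mu_x)$ is any sequence with finitely many values, for instance a sample of strong disorder. The infinitely many anharmonic particles meet the harmonic half-line through a single bond. Nevertheless, by Corollary \ref{noosc}, every conserved observable is central. In particular there are no non-central localized integrals of motion, even far from the contact.
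\end{example}

\appendix
\section{Proof of Proposition \ref{apriori}}

\emph{Position moments.} We use the Feynman--Kac representation; see \cite{AKKR}. Let $\gamma$ be the centred Gaussian measure on continuous $\beta$-periodic paths with covariance $(c_0-\dd^2/\dd s^2)^{-1}$. In this paragraph and the next two, inner products and norms of paths are those of $L^2(0,\beta)$. Consider the probability measure
$$\mu_n(\dd X)\propto\exp\Big(\sum_{\{x,y\}:x\sim y}\langle X_x,X_y\rangle-\sum_x\int_0^\beta V_x(X_x(s))\,\dd s\Big)\prod_{x\in\Lambda_n}\gamma(\dd X_x).$$
For every $s$, the law of $X(s)$ under $\mu_n$ is the law of $q$ in the state $\omega_n$.

Write $V_x=V^c+V^b$, with $V^c$ convex and bounded below, and $V^b$ bounded. For type (P) take the convex envelope as $V^c$, and for type (B) take $V^c=0$. Let $\nu_\eta$ be the probability measure proportional to $\exp(\langle\eta,X\rangle-\int V^c(X))\gamma(\dd X)$, and let $b_\eta$ be its mean. Given the other paths, the law of $X_x$ is at most a constant times $\nu_\eta$, where $\eta=\sum_{y\sim x}X_y$.

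The density of $\nu_\eta$ with respect to $\gamma$ is log-concave. By \cite[Theorem 5.1]{BL} and finite-dimensional approximation, the centred absolute moments of order $r\ge1$ of any continuous linear functional are no larger under $\nu_\eta$ than under $\gamma$. In particular the covariance operator of $\nu_\eta$ has norm at most $1/c_0$. Differentiating $b_{t\eta}$ in $t$ and using the Cauchy--Schwarz inequality, we get
$$\|b_\eta-b_0\|\le\|\eta\|/c_0,\qquad|b_\eta(0)-b_0(0)|\le C\|\eta\| .$$
Let $Y_r$ be the maximum over $x$ of the $L^r(\mu_n)$ norm of $\|X_x\|$. It is finite, because $\mu_n$ has a bounded density with respect to a Gaussian measure. The decomposition $X_x=b_\eta+(X_x-b_\eta)$ gives
$$Y_r\le\frac{2d}{c_0}\,Y_r+C\sqrt r,\qquad r\ge2 .$$
Since $2d<c_0$, we get $Y_r\le C\sqrt r$. The same decomposition at $s=0$ gives $\omega_n(|q_x|^r)^{1/r}\le C\sqrt r$. The constants are uniform because only finitely many potentials occur.

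\medskip
\emph{Momentum moments.} Let $U$ be the total potential energy in $H_n$, and let $1_x$ be the unit vector at $x$. A Brownian bridge from $q$ to $q+a1_x$ is a loop plus a linear path. Therefore
$$\omega_n(e^{iap_x})=e^{-a^2/2\beta}\int\exp\Big(-\int_0^\beta\big[U(X(s)+as\beta^{-1}1_x)-U(X(s))\big]\dd s\Big)\mu_n(\dd X).$$
Since $U\ge m^2|q|^2/2-C_n$, we may differentiate under the integral. Each derivative at $a=0$ is the expectation of a polynomial in the quantities $\int s^j\partial_x^jU(X(s))\,\dd s$ with $j\ge1$. These involve only $x$ and its neighbours, so the position bounds control them uniformly. Hence all even moments of $p_x$ are uniformly bounded. The standard oscillator estimate
$$\|K_\Lambda^j\varphi\|\le C\Big(\|\varphi\|+\sum_{x\in\Lambda}\big(\|p_x^{2j}\varphi\|+\|q_x^{2j}\varphi\|\big)\Big)$$
now gives (ii) for $\omega_n$.

\medskip
\emph{Passage to the limit.} The eigenfunctions of $H_n$ are Schwartz functions. Computing matrix elements in this basis shows that, for $P\in\cO$, the Hilbert--Schmidt valued function
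$$P_n[t]=e^{itH_n}P\rho_n^{1/2}e^{-itH_n}$$
has derivative $(\delta P)_n[t]$. By the moment bounds, uniformly in $n$,
\begin{equation}\label{taylor}
\|P_n[t]-P_n[0]\|_{\rm HS}\le C|t|,\qquad\|P_n[t]-P_n[0]-t(\delta P)_n[0]\|_{\rm HS}\le Ct^2 .
\end{equation}

The operator $K_\Lambda$ has compact resolvent. So the reduced density matrices of $\rho_n$ on $\Lambda$ are precompact in trace norm, and they converge along $\cU$ to a density matrix with the same moment bounds.

Let $\pi_R$ be the spectral projection of $K_\Lambda$ for $[0,R]$. For a bounded operator $a$ on $L^2(\R^\Lambda)$ we have $\pi_Ra\pi_R\in\cO$. By precompactness, $\sup_n\|a-\pi_Ra\pi_R\|_n\to0$ as $R\to\infty$. Together with \eqref{taylor}, this gives the continuity statement in (i), so that $a\in\mathbf M$ by (U3). The embedding is normal because its composition with the faithful normal state $\omega$ is normal. This proves (i), and also (ii) for $\omega$.

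Finally, for $P\in\cO$ acting on $\Lambda$, the operator $P\pi_R$ is bounded. The norms of $P(1-\pi_R)\rho_n^{1/2}$ and of $P(1-\pi_R)\Omega$ are $O(1/R)$, uniformly in $n$. The same holds for $\delta P$, with a larger $\Lambda$. The second inequality in \eqref{taylor} therefore passes to the limit:
$$\|P[t]-P[0]-t(\delta P)[0]\|\le Ct^2 .$$
This proves (iii).\qed

\end{document}
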